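\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\title{Optimal Regularity of Gromov--Witten Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\tb}{\bar\theta}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
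\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\maketitle

\begin{abstract}
We determine how moduli spaces of (perturbed) pseudo-holomorphic curves depend on the complex gluing parameters $t_j$ of the nodes. The regular locus has a canonical atlas whose transition maps are smooth functions of the coordinates and of the quantities $t_j\log|t_j|$, and this structure represents the moduli functor. The first logarithmic term is computed from the Nijenhuis tensor at the nodes, and the computation shows that no smaller class of functions suffices. For example, the space of conics for a tame almost complex structure $J$ on $\bC\bP^2$ is $C^1$ over the space of domains if and only if $J$ is integrable.
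\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Result}

Let $\pi:\cC\to\cS$ be a proper flat analytic family of prestable curves over a complex manifold, and let $(X,J)$ be a smooth almost complex manifold. Near a node, the family has the form $zw=t$ for a holomorphic function $t$ on $\cS$. Gluing theory shows that a regular $J$-holomorphic map on a nodal fibre extends to the nearby fibres. This article answers the question of how these extensions depend on $t$.

For integrable $J$ the moduli space is complex analytic \cite{RRS}. For general $J$, Swaminathan \cite[Theorem 3.5]{Sw} constructs a canonical rel--$C^\infty$ structure on the regular locus: the charts are smooth along the fibres over $\cS$ and continuous in $t$. Smooth structures are obtained in \cite{HWZ} and \cite{FOOO} by replacing $t$ with a different coordinate; see also the estimates in \cite{LS}. The sharpest general result known to us is due to Parker \cite{Parker}, who proves regularity of class $C^{\infty,\underline 1}$. For a function $f$ of one gluing parameter, this means that $f(t)-f(0)$ and its iterated derivatives under $t\partial_t$ and $\bar t\partial_{\bar t}$ are $O(|t|^\delta)$ for every $\delta<1$. In the other direction, Fukaya--Oh--Ohta--Ono \cite[Introduction]{FOOO} consider it likely that coordinate changes fail to be smooth in $t$ when $J$ is not integrable.

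A local example suggests the answer. Give $\bC^3$ the almost complex structure whose $(1,0)$-forms are spanned by $dy_1$, $dy_2$ and $dy_3-\bar y_1d\bar y_2$. The map
\begin{align}
(z,w)\mapsto(z,\ w,\ -2\bar t\log|z|)
\end{align}
is pseudo-holomorphic on each curve $zw=t$. Its last component is $0$ on the circle $|z|=1$ and $-2\bar t\log|t|$ on the circle $|w|=1$. We prove that, for every $J$ and to all orders, the singularities visible here generate all the others.

To state this, we use \textbf{differential spaces}, that is, spaces with a sheaf of functions closed under smooth composition. Let $\cS_{\log}$ be the differential space obtained from $\cS$ by adjoining $t\log|t|$ to the smooth functions, for every node.

\begin{theorem}[see Theorem \ref{rep}]\label{rep-intro}
The space of $J$-holomorphic maps from fibres of $\pi$ to $X$ is canonically a differential space over $\cS_{\log}$. This structure represents the moduli functor and commutes with base change. Near a regular map whose domain has nodes $z_jw_j=t_j$, $1\le j\le d$, it is isomorphic to an open subset of $\cS_{\log}\times\bR^r$. Explicitly, there are charts $(s,y)$ whose transition maps are $C^\infty$ functions of
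\begin{align}
s,\quad y,\quad t_1\log|t_1|,\ \ldots,\ t_d\log|t_d|.
\end{align}
In these charts the universal map is a $C^\infty$ function of the same variables, of the point of the domain and, near the $j^{\text{th}}$ node, of $t_j\log|z_j|$. Near a non-regular map, the moduli space is the zero set of finitely many functions on an open subset of some $\cS_{\log}\times\bR^r$.
\end{theorem}

The second result shows that Theorem \ref{rep-intro} is optimal. An \textbf{evaluation function} is a smooth function of $s\in\cS$ and of the values of the map at finitely many smooth points of its domain. At the $j^{\text{th}}$ node of a map $u$, let $N_j$ be the value of the Nijenhuis tensor of $J$ on the derivatives of $u$ along the two branches.

\begin{theorem}[see Theorem \ref{sharp}]\label{sharp-intro}
Near a regular map with all $N_j\ne0$, each $t_j\log|t_j|$ is itself an evaluation function. If $\pi$ is versal, an open subset of the regular locus has a $C^1$ structure making the projection to $\cS$ a $C^1$ submersion and all evaluation functions $C^1$ if and only if $N_j=0$ at every node of every map in it.
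\end{theorem}

Corollary \ref{conics} applies this to conics in $\bC\bP^2$. Remark \ref{coord-change} confirms the expectation of \cite{FOOO} for the charts considered here.

\begin{remark}
As in \cite{Sw}, we allow inhomogeneous terms in the equation, and Theorem \ref{rep} implies the main theorem of \cite{Sw} (Remark \ref{recover}). Our class of functions is strictly smaller than $C^{\infty,\underline1}$. Each of its members has a full asymptotic expansion in the monomials $t^a\bar t^b\log^c|t|$ with $c\le a+b$, whereas $C^{\infty,\underline1}$ contains $|t|$, $t\log^2|t|$ and $t\sin\log|t|$. Parker's theorem also covers exploded manifolds as targets, which we do not treat. Nor do we treat derived structures, for which see \cite{Pardon-rep,Steffens} when the domains are smooth and the programme described in \cite[\S6]{Pardon-rep} when they degenerate.
\end{remark}

\begin{remark}[Sources of the Method]
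The functorial formulation follows \cite{Sw}, and charts given by evaluation at points come from \cite[Appendix B]{Pardon-VFC} and \cite{Sw}. We cut the curve into necks and a thick part and match Fourier modes, as is done for integrable $J$ in \cite{RRS}. On a neck we solve the equation to infinite order and compare with the true solution. Melrose--Zhu \cite{MZ} use this strategy to obtain logarithmic expansions for the hyperbolic metrics on the fibres of a Lefschetz fibration. The logarithms arise from resonances, as in Dulac's expansions near a saddle point of a vector field. A term linear in $\log|z|$ also occurs in Yin's first order expansion of harmonic maps on necks \cite{Yin}.
\end{remark}

\subsection{Guide to the Article}

In \S\ref{diff}, we recall differential spaces and attach two of them to a family of curves.

In \S\ref{mod}, we define the moduli functor and state the representability theorem.

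In \S\ref{neck}, we prove the main analytic result, which describes holomorphic maps on the neck $zw=t$. The algebraic reason that our class of functions suffices is Lemma \ref{algebra}.

In \S\ref{constr}, we deduce representability from the ordinary inverse function theorem by treating the quantities $t_j\log|t_j|$ as independent variables. No earlier gluing theorem is used.

In \S\ref{nij}, we compute the first logarithmic term and prove Theorem \ref{sharp-intro}.

In \S\ref{stable}, we show that the structure descends to the orbifold of regular stable maps.

Appendix \ref{appx} contains two calculus lemmas needed in \S\ref{neck}.

\section{Differential Spaces}\label{diff}

\subsection{Basic Definitions}

The following notion is the sheaf-theoretic version of one due to Sikorski \cite{Sikorski}.

\begin{definition}
A \textbf{differential space} is a topological space $Y$ with a subsheaf $\cO_Y$ of the continuous real functions such that $F(f_1,\ldots,f_k)$ is a section of $\cO_Y$ whenever the $f_i$ are sections and $F\in C^\infty(\bR^k)$, $k\ge0$. A \textbf{morphism} is a continuous map which pulls back sections to sections.
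\end{definition}

A collection of continuous functions on open subsets of $Y$ \textbf{generates} such a sheaf, whose sections are locally smooth functions of finitely many members of the collection. Complex functions stand for their real and imaginary parts. A continuous map is a morphism as soon as it pulls back generators to sections. Subspaces and fibre products carry the sheaves generated by restrictions and pullbacks. Smooth manifolds form a full subcategory.

\subsection{Structures on a Family of Curves}

Write $C_s=\pi^{-1}(s)$, and let $\cC^\circ\subset\cC$ be the complement of the nodes of the fibres. Every node of $C_{s_0}$ has \textbf{nodal coordinates} $(z,w,t)$. These identify a neighborhood of the node, over $\cS$, with a neighborhood of $(0,0,s_0)$ in
\begin{align}
\{(z,w,s)\in\bC^2\times\cS\mid zw=t(s)\},
\end{align}
where $t$ is holomorphic and $t(s_0)=0$ \cite[Chapter X, \S2]{ACG}. The ideal $(t)$ is independent of the choice, since it defines the image of the singular subspace $z=w=0$ of $\pi$. The functions $t\log|t|$, $t\log|z|$ and $t\log|w|$ are continuous when extended by zero over $t=0$.

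\begin{definition}
The differential space $\cS_{\log}$ is $\cS$ with the sheaf generated by the smooth functions and the functions $t\log|t|$, for all nodal coordinates. The differential space $\cC_{\log}$ is $\cC$ with the sheaf generated by the local holomorphic functions, the pullbacks of functions on $\cS_{\log}$, and the functions $t\log|z|$ and $t\log|w|$, for all nodal coordinates.
\end{definition}

\begin{remark}\label{generators}
Choose nodal coordinates $(z_j,w_j,t_j)$ at the $d$ nodes of $C_{s_0}$ and put
\begin{align}
\sigma(s)=\big(t_1(s)\log|t_1(s)|,\ \ldots,\ t_d(s)\log|t_d(s)|\big)\in\bC^d.
\end{align}
For a unit $g$ we have $gt\log|gt|=g\cdot t\log|t|+gt\log|g|$. Hence, near $s_0$, the functions on $\cS_{\log}$ are those locally of the form $F(s,\sigma(s))$ with $F$ smooth. Where $z\neq0$, the function $t\log|z|$ is smooth and $t\log|w|=t\log|t|-t\log|z|$; the same holds with $z,w$ exchanged. So on $\cC^\circ$ the smooth functions and the pullbacks from $\cS_{\log}$ generate. In particular, a smooth local section of $\cC^\circ\to\cS$ is a morphism from an open subset of $\cS_{\log}$ to $\cC_{\log}$.
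\end{remark}

\section{Moduli Problem}\label{mod}

\subsection{The Moduli Functor}

Let $\dim X=2n$. As in \cite[\S3.1]{Sw}, fix a finite dimensional real vector space $E$ and a linear map
\begin{align}
P:E\to C^\infty(\cC^\circ\times X,\ \Omega^{0,1}_{\cC^\circ/\cS}\boxtimes_\bC T_X)
\end{align}
whose values have supports proper over $\cS$. A \textbf{solution} is a triple $m=(s,u,e)$, with $s\in\cS$, $e\in E$ and $u:C_s\to X$ continuous and smooth on the normalization $\tilde C_s$, such that
\begin{align}\label{pde}
\delbar_Ju+P(e)(\cdot,u(\cdot))=0.
\end{align}
Linearizing in $(u,e)$ gives a Fredholm operator
\begin{align}
D_m:\Omega^0(C_s,u^*T_X)\oplus E\to\Omega^{0,1}(\tilde C_s,u^*T_X),
\end{align}
where sections on $C_s$ are continuous at the nodes. We call $m$ \textbf{regular} if $D_m$ is onto.

Let $M$ be the set of all solutions and $\rho:M\to\cS$ the projection. We give $M$ the $C^0$ topology. By \cite[Lemma 3.13]{Sw}, a map $Y\to M$ from a topological space is continuous exactly when the induced maps $Y\to\cS$, $Y\to E$ and $Y\times_\cS\cC\to X$ are. The class $u_*[C_s]$, and with it the index of $D_m$, is locally constant on $M$.

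\begin{definition}[Moduli Functor $\fM$]
For a differential space $Y$, let $\fM(Y)$ be the set of triples of morphisms
\begin{align}
Y\to\cS_{\log},\qquad Y\times_{\cS_{\log}}\cC_{\log}\to X,\qquad Y\to E
\end{align}
which give a solution at each point of $Y$. Pullback makes $\fM$ a contravariant functor.
\end{definition}

\begin{definition}
An \textbf{evaluation function} is a function on an open subset of $M$, presented locally as a smooth function of $s,e,u(x_1(s)),\ldots,u(x_l(s))$, where the $x_i$ are smooth local sections of $\cC^\circ$. Differentiating the presentation of such a function $f$ in $(u,e)$ gives a linear map $d_mf$ on $\Omega^0(\tilde C_s,u^*T_X)\oplus E$. An $\bR^r$-valued evaluation function $\kappa$ is \textbf{admissible} at $m$ if $d_m\kappa:\ker D_m\to\bR^r$ is an isomorphism.
\end{definition}

Admissible functions exist at every $m$. Indeed, $\ker D_m$ is finite dimensional, and its elements are separated by their $E$-components and their values at smooth points.

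\begin{theorem}\label{rep}
Give $M$ the sheaf generated by the evaluation functions and the pullbacks of functions on $\cS_{\log}$.
\begin{enumerate}[\normalfont(1)]
\item The differential space $M$ represents $\fM$.
\item The regular locus is open. If $m$ is regular and $\kappa$ is admissible at $m$, then $\kappa$ is admissible near $m$, and $(\rho,\kappa)$ is an isomorphism from a neighborhood of $m$ to an open subset of $\cS_{\log}\times\bR^r$.
\item Every $m\in M$ has a neighborhood isomorphic over $\cS_{\log}$ to the zero set of a morphism from an open subset of $\cS_{\log}\times\ker D_m$ to $\coker D_m$.
\item For a holomorphic map $\cS'\to\cS$ of complex manifolds, the moduli space of the pulled back problem is $\cS'_{\log}\times_{\cS_{\log}}M$.
\end{enumerate}
\end{theorem}

\subsection{Preliminary Observations}

\begin{lemma}\label{classify}
The map $Y\to M$ defined by an element of $\fM(Y)$ is a morphism. Consequently, Theorem \ref{rep}(1) holds if the universal map $M\times_{\cS_{\log}}\cC_{\log}\to X$ is a morphism.
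\end{lemma}
\begin{proof}
The map $Y\to M$ is continuous, and its compositions to $\cS_{\log}$ and $E$ are morphisms. By Remark \ref{generators}, a smooth local section $x$ of $\cC^\circ$ induces a local section of $Y\times_{\cS_{\log}}\cC_{\log}\to Y$ which is a morphism. So $u(x(s))$ also pulls back to a morphism, which proves the first claim. If the universal map is a morphism, pulling it back inverts the map $\fM(Y)\to\operatorname{Hom}(Y,M)$.
\end{proof}

We will use two standard facts on interior regularity for equations of the form \eqref{pde} whose coefficients depend smoothly on a parameter.
\begin{enumerate}
\item[(E1)] Solutions of class $W^{1,4}_{\rm loc}$ are smooth. If the parameters converge and the solutions converge in $C^0_{\rm loc}$, then the solutions converge in $C^\infty_{\rm loc}$. See \cite[Appendix B]{MS} and \cite[Lemma 6.3]{Sw}.
\item[(E2)] A family of solutions which is smooth as a map from a Hilbert manifold to $W^{1,4}_{\rm loc}$ is smooth as a map to $C^k_{\rm loc}$, for every $k$.
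\end{enumerate}
To deduce (E2), note that each derivative of the family solves a linear Cauchy--Riemann equation whose right side involves only lower derivatives of the family. By (E1), interior estimates and induction, all these derivatives are locally bounded as multilinear maps to $C^k_{\rm loc}$. Taylor's formula then gives (E2).

\section{Holomorphic Maps on a Neck}\label{neck}

\subsection{Preparations}

Let $q:\bC^n\to\operatorname{Mat}_n(\bC)$ be smooth and compactly supported with $\|q\|_{C^1}\le\varepsilon$, where the small constant $\varepsilon=\varepsilon(n)$ is fixed in Lemma \ref{fibre}. Let $J_q$ be the almost complex structure for which the $\bC^n$-valued form $\omega=dy+q(y)d\bar y$ has type $(1,0)$. Write $\bD$ for the closed unit disc, and put
\begin{align}
\cN=\{(z,w)\in\bD^2\mid|zw|<1/4\},\qquad A_t=\{(z,w)\in\cN\mid zw=t\}.
\end{align}
Throughout this section we use the notation
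\begin{gather}
t=zw,\qquad\sigma_+=t\log|z|,\qquad\sigma_-=t\log|w|,\qquad\sigma=\sigma_++\sigma_-=t\log|t|,\\
\iota=(z,w,\sigma_+,\sigma_-):\cN\to\bD^4,\qquad\tb=\bar z\partial_{\bar z}-\bar w\partial_{\bar w}.
\end{gather}
The vector field $\tb$ is tangent to each $A_t$, and $u:A_t\to\bC^n$ is $J_q$-holomorphic exactly when
\begin{align}
\cF(u):=\tb u+q(u)\,\tb\bar u=0.
\end{align}

The \textbf{boundary data} $\Pi u$ of a continuous map $u$ on $A_t$ is the pair consisting of the nonnegative Fourier modes in $z$ of $u|_{|z|=1}$ and the positive Fourier modes in $w$ of $u|_{|w|=1}$. Let $\cH$ be the space of pairs $h=(h_+,h_-)$ of smooth maps $\bD\to\bC^n$ which are holomorphic in the interior and satisfy $h_-(0)=0$. If $u$ is smooth, then $\Pi u\in\cH$. We identify $h\in\cH$ with the function $h_+(z)+h_-(w)$ on $\cN$, so that $\Pi(h|_{A_t})=h$ for all $t$.

Let $\cP$ be an open subset of a separable Hilbert space. A map $h:\cP\to\cH$ is called smooth if $h_\pm$ are smooth on $\bD\times\cP$. Estimates written with $O(\cdot)$ hold as $t\to0$, uniformly on $A_t$ and locally uniformly in $p\in\cP$. A smooth function on $(\cN\setminus A_0)\times\cP$ is \textbf{moderate} if each of its derivatives is $O(|t|^{-c})$ for some $c$.

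\begin{theorem}\label{neck-thm}
Let $h:\cP\to\cH$ be smooth with $\|h(p)\|_{C^1}<1$. For each $t$ and $p$ there is a unique smooth $J_q$-holomorphic map $A_t\to\bC^n$ with boundary data $h(p)$. These maps are given by
\begin{align}
u(z,w,p)=U(z,w,t\log|z|,t\log|w|,p)
\end{align}
for a smooth function $U:\cN\times\bD^2\times\cP\to\bC^n$.
\end{theorem}

\subsection{The Equation on a Single Fibre}

In this subsection only, we read $\tb$ on the two discs of $A_0$ as $\partial_{\bar z}$ and $\partial_{\bar w}$. Elements of $W^{1,4}(A_0)$ are required to agree at the two origins.

\begin{lemma}\label{fibre}
There are $\varepsilon,C>0$, depending only on $n$, with the following property. For $|t|<1/4$ and $h\in\cH$ with $\|h\|_{C^1}<1$, there is a unique $u\in W^{1,4}(A_t)$ with $\cF(u)=0$ and $\Pi u=h$. The linearization of $\cF$ at $u$ maps $W^{1,4}\cap\ker\Pi$ isomorphically to $L^4$. If $t\ne0$, every smooth $v:A_t\to\bC^n$ satisfies
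\begin{align}\label{stability}
\|u-v\|_{C^0}\le C\big(|\log|t||\cdot\|\cF(v)\|_{C^0}+\|\Pi v-h\|_{C^1}\big).
\end{align}
\end{lemma}
\begin{proof}
For $t\ne0$, identify $A_t$ with $\{|t|\le|z|\le1\}$ and use the cylindrical metric $|dz|/|z|$. Put $Z_j=A_t\cap\{e^{-j-1}\le|z|\le e^{-j}\}$ and
\begin{align}
\|\eta\|_L=\sum_{j\ge0}\|\eta\|_{L^4(Z_j)},\qquad\|u\|_W=\|u\|_{C^0}+\|du\|_L.
\end{align}
For $t=0$, let $L$ and $W$ be $L^4$ and $W^{1,4}$ with the Euclidean norms. In both cases $\|h\|_W\le C\|h\|_{C^1}$, because for $t\neq0$ we have $|dh|\le C(|z|+|w|)\|h\|_{C^1}$.

Let $W_0=W\cap\ker\Pi$. By Laurent expansion, $\tb:W_0\to L$ is injective. We claim that it has an inverse $T$ which is bounded independently of $t$. For $t\ne0$, let $T\eta$ be the convolution of $1/\pi z$ with $\eta/\bar z$, extended by zero to $\bC$. This function is holomorphic on $|z|<|t|$ and on $|z|>1$, and it vanishes at infinity. Hence $\Pi T\eta=0$. Suppose that $\eta$ is supported in $\{e^{-1}\le|z|\le1\}$. The H\"older and Calder\'on--Zygmund inequalities bound $\sup_\bC|T\eta|$ and the Euclidean $L^4$ norm of $dT\eta$ by $C\|\eta\|_L$. For $|z|\le e^{-2}$ or $|z|\ge e$, the Cauchy estimates give
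\[
|z\partial_zT\eta|\le C\min(|z|,|z|^{-1})\|\eta\|_L.
\]
These bounds are summable over the infinite cylinder. Since $T$ commutes with dilations, $\|T\eta\|_W\le C\|\eta\|_L$ holds for $\eta$ supported in any $Z_j$, and hence for all $\eta$. For $t=0$, take the Cauchy transform on each disc and add a constant on the second so that the values at the origins agree.

Set $Q(u)=q(u)\tb\bar u$. From $Q(u)-Q(v)=(q(u)-q(v))\tb\bar u+q(v)\tb(\bar u-\bar v)$ we get
\begin{align}\label{lipschitz}
\|Q(u)-Q(v)\|_L\le C\varepsilon(1+\|u\|_W)\|u-v\|_W
\end{align}
for all $u,v\in W$. For small $\varepsilon$, the map $\xi\mapsto-TQ(h+\xi)$ is therefore a contraction of the unit ball of $W_0$. Its fixed point gives a solution $u=h+\xi$ with $\|u\|_W\le C$. The linearization $\tb+dQ(u):W_0\to L$ has an inverse of norm at most $2\|T\|$. For any $v\in W$ with $\Pi v\in\cH$, we have $v=\Pi v+T\tb v$, and so
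\[
u-v=(h-\Pi v)-T\cF(v)-T(Q(u)-Q(v)).
\]
By \eqref{lipschitz}, the last term has norm at most $\frac12\|u-v\|_W$. This proves uniqueness and \eqref{stability}.
\end{proof}

Fix $h:\cP\to\cH$ as in Theorem \ref{neck-thm}, and let $u$ be the function on $\cN\times\cP$ assembled from these solutions. Let $\cD_0$ be the linearization of the equation on $A_0$ at $u(\cdot,p)$.

\begin{lemma}\label{moderate}
\begin{enumerate}[\normalfont(1)]
\item The function $u$ is smooth and moderate on $(\cN\setminus A_0)\times\cP$.
\item The functions $u(z,0,p)$ and $u(0,w,p)$ are smooth on $\bD\times\cP$. If $\eta$ is a pair of smooth maps $\bD\times\cP\to\bC^n$ and $g:\cP\to\cH$ is smooth, then the solution of $\cD_0\xi=\eta$, $\Pi\xi=g$ is smooth on both copies of $\bD\times\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $t=e^{-R-i\alpha}$ and parametrize $A_t$ by $z=e^{-Rx-i(\vartheta+\phi)}$, where $(x,\vartheta)\in[0,1]\times S^1$ and $\phi$ is an auxiliary parameter. Then $\tb=-\frac12(R^{-1}\partial_x+i\partial_\vartheta)$. The spaces $W_0$ and $L$ become fixed spaces of functions on $[0,1]\times S^1$, and their norms are equivalent to the standard $W^{1,4}$ and $L^4$ norms up to powers of $R$.

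The map $(R,\alpha,\phi,p,\xi)\mapsto\cF(h(p)+\xi)$ is smooth for these fixed norms. At the solution, each of its derivatives is bounded by a polynomial in $R$, locally uniformly in $p$. By the proof of Lemma \ref{fibre}, so is the inverse of its derivative in $\xi$. The implicit function theorem shows that $u\in W^{1,4}\subset C^0$ depends smoothly on $(R,\alpha,\phi,p)$. Differentiating the equation repeatedly shows that all its derivatives in these variables are polynomially bounded in $R$.

Changing $\phi$ translates $\vartheta$. Thus $(\vartheta,R,\alpha,p)\mapsto u(\cdot,\vartheta)$ is a smooth map to $C^0[0,1]$ with polynomially bounded derivatives. The equation
\begin{align}\label{radial}
\partial_xu=-R\,J_q(u)\,\partial_\vartheta u
\end{align}
upgrades this statement from $C^k[0,1]$ to $C^{k+1}[0,1]$, for every $k$. Finally, the derivatives of $x,\vartheta,R,\alpha$ with respect to $(z,w)$ are bounded by powers of $|t|^{-1}$, since $|z|,|w|\ge|t|$ and $R>1$.

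(2) Consider the problem $\cF(v)=\lambda\eta(p)$, $\Pi v=h(p)+\lambda g(p)$ on $A_0$, and rotate its data through an angle $\phi$. By the implicit function theorem, the solution $v\in W^{1,4}$ is smooth in $(\lambda,\phi,p)$ near $\lambda=0$. The argument just given, with an inhomogeneous term in \eqref{radial}, gives joint smoothness away from the origins and up to the boundary. Near the origins it follows from (E2). At $\lambda=0$ we have $v=u$ and $\partial_\lambda v=\xi$.
\end{proof}

\subsection{Formal Expansions}

Let $\cR$ be the ring of complex functions on $\cN\times\cP$ of the form $F(\iota(z,w),p)$, with $F$ smooth on $\bD^4\times\cP$. It is closed under conjugation and smooth composition, and its elements are moderate. Membership of a vector valued function in a ring or an ideal is meant componentwise. We have
\begin{align}
\tb t=\tb\bar t=0,\qquad\tb\sigma_\pm=\pm t/2,\qquad\tb\bar\sigma_\pm=\pm\bar t/2.
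\end{align}
So $\tb$, extended by continuity over $t=0$, is a derivation of $\cR$ with values in the ideal $(\bar z,\bar w,t)$.

Let $\fn\subset\cR$ be the ideal generated by
\begin{align}\label{n-gens}
zw,\quad z\bar w,\quad\sigma_+,\quad\sigma_-\quad\text{and their conjugates.}
\end{align}
It consists exactly of the elements vanishing on $A_0\times\cP$. To see this, apply Hadamard's lemma to a representative $F$ in the variables $\sigma_\pm$, and then apply it to $F(z,w,0,0,p)$ in $z$ and in $w$. The derivation $\tb$ preserves each power $\fn^k$.

Let $\Lambda$ be the $\bC$-algebra of functions on $\cN$ generated by $z,w,\sigma_\pm$ and their conjugates. It has a basis consisting of the functions
\begin{align}\label{basis}
z^a\bar z^bw^c\bar w^d\log^i|z|\log^j|w|,\qquad i+j\le\min(a,c)+\min(b,d).
\end{align}
Give such a function the bidegree $(a+b,c+d)$ and the degree $a+b+c+d$. Let $I\subset\Lambda$ be the ideal $(\bar z,\bar w,t)$, and let $\fn_\Lambda\subset\Lambda$ be the ideal generated by \eqref{n-gens}. The monomials of bidegree $(1,1)$ in the generators of $\Lambda$ are exactly those in \eqref{n-gens}. Hence $\fn_\Lambda^k$ is spanned by the functions \eqref{basis} with $a+b\ge k$ and $c+d\ge k$.

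\begin{lemma}\label{algebra}
The derivation $\tb$ preserves bidegree, and $\tb\Lambda=I$. In particular, $\tb$ maps $\fn_\Lambda^k$ onto $\fn_\Lambda^k\cap I$ in each degree.
\end{lemma}
\begin{proof}
Put $\ell_+=\log|z|$, $\ell_-=\log|w|$ and $\nu=\min(a,c)+\min(b,d)$. For a polynomial $g$ of degree at most $\nu$,
\begin{align}
\tb\big(z^a\bar z^bw^c\bar w^d\,g(\ell_+,\ell_-)\big)=z^a\bar z^bw^c\bar w^d\Big((b-d)g+\tfrac12(\partial_{\ell_+}-\partial_{\ell_-})g\Big).
\end{align}
If $b\ne d$, the operator acting on $g$ is invertible. If $b=d$, its image consists of the polynomials of degree less than $\nu$. Thus $\tb\Lambda$ is spanned by the functions \eqref{basis} with $b\ne d$ or $i+j<\nu$.

Multiplying a function \eqref{basis} by $t$ increases $\nu$. Multiplying it by $\bar z$ or $\bar w$ either produces unequal exponents $b,d$ or increases $\min(b,d)$. In each case the product lies in $\tb\Lambda$, so $I\subset\tb\Lambda$. The reverse inclusion holds because $\tb$ maps the generators of $\Lambda$ into $I$.
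\end{proof}

For $f=F(\iota,p)\in\cR$, take the Taylor series of $F$ at the origin of $\bD^4$, giving $z,w$ weight $1$ and $\sigma_\pm$ weight $2$, and compose it with $\iota$. The result is a formal series $\hat f=\sum_kf_k$, where $f_k\in\Lambda\otimes C^\infty(\cP)$ has degree $k$. It does not depend on $F$. Indeed, $f(\lambda z,\lambda w,p)$ is asymptotic to $\sum_kf_k(\lambda z,\lambda w,p)$ as $\lambda\to0^+$, and the $k^{\text{th}}$ term is $\lambda^k$ times a polynomial in $\log\lambda$ with constant term $f_k(z,w,p)$. The map $f\mapsto\hat f$ is a ring homomorphism which commutes with $\tb$ and with conjugation.

Let $\mathsf M_k$ be the set of monomials of degree $k$ in the real and imaginary parts of $t$ and $\sigma$. These are real elements of $\fn^k$ which are constant on each $A_t$. A function is \textbf{flat} at a point if its Taylor series there vanishes.

\begin{lemma}\label{flat-part}
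If $f\in\fn^k$ and $\hat f=0$, then
\begin{align}
f\equiv\sum_{\mu\in\mathsf M_k}\mu\cdot\big(\eta_\mu^+(z,p)+\eta_\mu^-(w,p)\big)\pmod{\fn^{k+1}},
\end{align}
where the $\eta_\mu^\pm$ are smooth on $\bD\times\cP$ and flat along $\{0\}\times\cP$.
\end{lemma}
\begin{proof}
Let $m_1,\ldots,m_l$ be the products of $k$ of the generators \eqref{n-gens}, and write $f=\sum m_iF_i(\iota,p)$. We first arrange that the $F_i$ are flat at the origin.

Let $S$ be the weighted polynomial ring in the four coordinates of $\bD^4$ and their conjugates. The kernel of the map $S^l\to\Lambda$, $(G_i)\mapsto\sum m_iG_i\circ\iota$, is a graded submodule. It therefore has finitely many homogeneous generators $G^{(j)}$. Since $\hat f=0$, each homogeneous part of the Taylor series of $(F_i)$ lies in this kernel, for every $p$. Choosing linear splittings in each degree, we can write that series as $\sum_j\hat\Psi_jG^{(j)}$, where the formal series $\hat\Psi_j$ have coefficients in $C^\infty(\cP)$. Lemma \ref{borel} realizes them by smooth functions $\Psi_j$. Subtracting $\sum_j\Psi_jG^{(j)}$ from $(F_i)$ leaves $f$ unchanged and makes the $F_i$ flat at the origin.

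Now $F_i(\iota,p)\equiv F_i(z,0,0,0,p)+F_i(0,w,0,0,p)$ modulo $\fn$, since the two sides agree on $A_0$. The identities
\[
z\bar w=\bar t\,z/\bar z,\qquad\sigma_+=t\log|z|,\qquad\sigma_-=\sigma-t\log|z|
\]
express $m_i$ as a combination of the $\mu\in\mathsf M_k$ whose coefficients are polynomials in $z/\bar z$, $\bar z/z$ and $\log|z|$. Multiplication by these coefficients preserves the smooth functions which are flat at $z=0$. This puts $m_iF_i(z,0,0,0,p)$ in the required form, and the other term is symmetric.
\end{proof}

\subsection{Approximate Solutions}

Let $\fb^k$ be the space of $\cH$-valued functions of $(t,p)$ of the form $\sum_{\mu\in\mathsf M_k}\mu\,g_\mu(t,\sigma,p)$, with $g_\mu:\bD^2\times\cP\to\cH$ smooth. Modulo $\fb^{k+1}$, we may take the $g_\mu$ to depend on $p$ alone. We have $\iota=(z,t\bar z,0,\sigma)$ on $|z|=1$ and $\iota=(t\bar w,w,\sigma,0)$ on $|w|=1$. Applying $\Pi$ fibrewise therefore gives
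\begin{align}\label{boundary-order}
\Pi(\fn^k)\subset\fb^k,\qquad\Pi f\equiv\Pi(f|_{A_0})\pmod{\fb^1}\quad\text{for }f\in\cR.
\end{align}

\begin{proposition}\label{approx}
There are $v_1,v_2,\ldots\in\cR$ such that
\begin{align}
v_{k+1}-v_k\in\fn^k,\qquad\cF(v_k)\in\fn^k,\qquad\Pi v_k-h\in\fb^k.
\end{align}
\end{proposition}
\begin{proof}
We extend a function $\xi$ on $A_0$ to $\cN$ by the formula $\xi(z,0)+\xi(0,w)-\xi(0,0)$. Let $v_1$ be this extension of $u|_{A_0}$. It lies in $\cR$ by Lemma \ref{moderate}(2). The function $\cF(v_1)$ vanishes on $A_0$, so it lies in $\fn$, and $\Pi v_1-h\in\fb^1$ by \eqref{boundary-order}.

Suppose that $v_k$ has been constructed, and define
\begin{align}
\cD\xi=\tb\xi+q(v_1)\tb\bar\xi+(dq(v_1)\xi)\,\tb\bar v_1.
\end{align}
This real linear operator preserves $\fn^k$ and commutes with multiplication by each $\mu\in\mathsf M_k$. Since $v_k\equiv v_1$ modulo $\fn$ and $2k\ge k+1$, Taylor's formula gives
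\begin{align}\label{newton}
\cF(v_k+\xi)\equiv\cF(v_k)+\cD\xi\pmod{\fn^{k+1}}\qquad\text{for }\xi\in\fn^k.
\end{align}
We remove the error $\eta=\cF(v_k)$ in two steps.

\emph{Step 1: at the node.} Both terms of $\cF(v_k)$ lie in the ideal $(\bar z,\bar w,t)$. Hence the terms of $\hat\eta$ lie in $\fn_\Lambda^k\cap I$. For the same reason, the formal expansion $\hat\cD$ of $\cD$ takes series with terms in $\fn_\Lambda^k$ to series with terms in $\fn_\Lambda^k\cap I$. It is the sum of the operator
\[
\xi\mapsto\tb(\xi+q_0\bar\xi),\qquad q_0=q(u(0,0,p)),
\]
and of an operator which strictly raises degree. The map $\xi\mapsto\xi+q_0\bar\xi$ is an automorphism of each graded piece of $\fn_\Lambda^k$, depending smoothly on $p$. By Lemma \ref{algebra}, we can solve $\hat\cD\hat\xi=-\hat\eta$ degree by degree, with the terms of $\hat\xi$ in $\fn_\Lambda^k\otimes C^\infty(\cP)$.

Write $\hat\xi$ as a combination of the products $m_i$ of $k$ generators \eqref{n-gens}, and apply Lemma \ref{borel} to the coefficients. This gives $\xi'\in\fn^k$ such that $\eta+\cD\xi'\in\fn^k$ has zero expansion.

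\emph{Step 2: along the two discs.} By Lemma \ref{flat-part} and \eqref{boundary-order},
\begin{align*}
\eta+\cD\xi'&\equiv\sum_{\mu\in\mathsf M_k}\mu\cdot(\eta_\mu^++\eta_\mu^-)\pmod{\fn^{k+1}},\\
\Pi(v_k+\xi')-h&\equiv\sum_{\mu\in\mathsf M_k}\mu\,g_\mu(p)\pmod{\fb^{k+1}}.
\end{align*}
On the two discs of $A_0$, the operator $\cD$ restricts to $\bar z\cD_0$ and $-\bar w\cD_0$. The functions $\eta_\mu^+/\bar z$ and $\eta_\mu^-/\bar w$ are smooth, by flatness. Lemma \ref{moderate}(2) therefore gives smooth $\xi_\mu$ on $A_0\times\cP$ with $\cD\xi_\mu=-\eta_\mu^\pm$ on the two discs and $\Pi\xi_\mu=-g_\mu$. After extending $\xi_\mu$ to $\cN$, we have
\[
\cD\xi_\mu+\eta_\mu^++\eta_\mu^-\in\fn,\qquad\Pi\xi_\mu+g_\mu\in\fb^1.
\]
By \eqref{newton}, the function $v_{k+1}=v_k+\xi'+\sum_\mu\mu\,\xi_\mu$ has the required properties.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{neck-thm}}

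Existence and uniqueness follow from Lemmas \ref{fibre} and \ref{moderate}. Let $y$ be the vector of real and imaginary parts of the generators \eqref{n-gens}, so that $y=O(|\sigma|)$. Write
\[
v_{k+1}-v_k=\sum_{|\alpha|=k}y^\alpha c_\alpha(\iota,p),\qquad v_1=c_0(\iota,p),
\]
with $c_\alpha$ smooth on $\bD^4\times\cP$. Lemma \ref{borel} gives a smooth function $G$ with Taylor series $\sum c_\alpha y^\alpha$, where $y$ is regarded as an independent variable. Then $v=G(y,\iota,p)$ lies in $\cR$, and $v-v_k=O(|\sigma|^k)$ for every $k$.

By \eqref{stability} and Proposition \ref{approx}, $u-v_k=O(|\log|t||\cdot|\sigma|^k)$. Hence $u-v=O(|t|^k)$ for every $k$. Moreover, $u-v$ vanishes on $A_0$ and is moderate by Lemma \ref{moderate}(1). By Lemma \ref{flat}, it is smooth on $\cN\times\cP$. Adding it to a smooth representative of $v$ gives $U$. \qed

\section{Construction of $\fM$}\label{constr}

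\subsection{Preparations}

Let $m_0=(s_0,u_0,e_0)$ be regular and let $\kappa$ be admissible at $m_0$. We may assume $\kappa(m_0)=0$. Put $C=C_{s_0}$ and $D=D_{m_0}$, and let $\nu_1,\ldots,\nu_d$ be the nodes of $C$. We shrink $\cS$ around $s_0$ as needed.

Choose coordinates on $X$ centred at $u_0(\nu_j)$ with $J(0)=i$. Near the origin, $J=J_{q_j}$ for a smooth $q_j$ with $q_j(0)=0$. After dilating the coordinates and cutting off, we may assume that $q_j$ is as in \S\ref{neck} and that $J=J_{q_j}$ on the unit ball.

Next choose nodal coordinates $(z_j,w_j,t_j)$ at $\nu_j$. After rescaling $z_j$ and $w_j$ by a positive constant, they are defined for $|z_j|,|w_j|\le2$. We can also arrange that these regions are disjoint, that they avoid the supports of the $P(e)$ and the sections occurring in $\kappa$, and that $u_0$ is as $C^4$-small on them as we wish. Assume $|t_j|<1/4$. The \textbf{necks} are the regions $|z_j|,|w_j|\le1$.

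Remove the regions $|z_j|,|w_j|<\frac12$ from the fibres. What remains is a smooth bundle of compact surfaces with boundary. Trivialize it as $\Sigma\times\cS$ so that the coordinates on the collars $\frac12\le|z_j|\le2$ and $\frac12\le|w_j|\le2$ are preserved. The surface $\Sigma$ meets the necks in the union $B$ of the annuli
\[
B_j^+=\{\tfrac12\le|z_j|\le1\},\qquad B_j^-=\{\tfrac12\le|w_j|\le1\}.
\]
For a function on $B$, the boundary data $\Pi$ are defined on the outer circles as in \S\ref{neck}. Let $\Pi'$ record the complementary modes on the inner circles, namely the negative modes on $|z_j|=\frac12$ and the nonpositive modes on $|w_j|=\frac12$. On the Sobolev space $H^3(B)$, we regard $\Pi$ and $\Pi'$ as taking values in the spaces of $H^{5/2}$ functions with the indicated modes. Denote the target of $\Pi'$ by $\cH'$.

\begin{lemma}\label{overlap}
The map $(\Pi,\Pi')$ is an isomorphism on the space of $H^3$ solutions of $D\xi=0$ on $B$. Two $J$-holomorphic maps on $B$ which are $H^3$-close to $u_0$ and have the same image under $(\Pi,\Pi')$ are equal.
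\end{lemma}
\begin{proof}
The operator $\tb:H^3(B)\to H^2(B)$ is onto, and $(\Pi,\Pi')$ is an isomorphism on its kernel by Laurent expansion. Since $q_j(0)=0$ and $u_0$ is $C^4$-small, the derivative of $(\cF,\Pi,\Pi')$ at $u_0$ is close to $(\tb,\Pi,\Pi')$. So it is an isomorphism. This gives the first claim, and the inverse function theorem gives the second.
\end{proof}

\subsection{The Matching Equation}

Let $\cZ$ be the space of triples $\zeta=(s,u,e)$, with $u\in H^3(\Sigma,X)$, which solve \eqref{pde} on $\Sigma$. Let $\zeta_0$ be the restriction of $m_0$. The linearization at $\zeta_0$ in $(u,e)$ is onto, since a form on $\Sigma$ can be extended to $\tilde C$ and $D$ is onto. Hence, near $\zeta_0$, the space $\cZ$ is a separable Hilbert manifold and $\cZ\to\cS$ is a submersion. We replace $\cZ$ by a small coordinate neighborhood of $\zeta_0$. Its vertical tangent space $V$ at $\zeta_0$ consists of the $H^3$ solutions of $D(\xi,\dot e)=0$ on $\Sigma$.

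The outer circles of $B$ lie in the interior of $\Sigma$. By (E2), the boundary data of $u$ on the $j^{\text{th}}$ neck define a smooth map $h_j:\cZ\to\cH$, and $\|h_j\|_{C^1}<1$. For the same reason, $\kappa$ is smooth on $\cZ$. Apply Theorem \ref{neck-thm} to $q_j$ and $h_j$, with $\cP=\cZ$, to obtain $U_j$.

We now let $\sigma\in\bC^d$ be an \emph{independent} variable near $0$. Writing $t=t_j(s)$, define $\mathsf n(\zeta,\sigma)\in H^3(B)$ by
\begin{align}\label{neck-map}
\mathsf n(\zeta,\sigma)=
\begin{cases}
U_j(z,\ t/z,\ t\log|z|,\ \sigma_j-t\log|z|,\ \zeta)&\text{on }B_j^+,\\
U_j(t/w,\ w,\ \sigma_j-t\log|w|,\ t\log|w|,\ \zeta)&\text{on }B_j^-.
\end{cases}
\end{align}
This is a smooth function of $(\zeta,\sigma)$. When $\sigma=\sigma(s)$, it is the restriction to $B$ of the solutions on the necks with boundary data $h_j(\zeta)$. Define the smooth map
\begin{align}
\cG(\zeta,\sigma)=\Pi'\big(u-\mathsf n(\zeta,\sigma)\big)\in\cH'.
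\end{align}

\begin{lemma}\label{matching}
A solution $m$ near $m_0$ is determined by its restriction $\zeta$ to $\Sigma$, which is near $\zeta_0$ and satisfies $\cG(\zeta,\sigma(s))=0$. Conversely, every $\zeta$ near $\zeta_0$ with $\cG(\zeta,\sigma(s))=0$ extends to a solution, given on the $j^{\text{th}}$ neck by $U_j(\iota(z_j,w_j),\zeta)$.
\end{lemma}
\begin{proof}
Restriction to $\Sigma$ is continuous by (E1). If $m$ is near $m_0$, its map takes each neck into the unit ball of the chosen coordinates. By uniqueness in Theorem \ref{neck-thm}, it equals $U_j(\iota,\zeta)$ there. This proves the first claim.

For the converse, $U_j(\iota,\zeta)$ takes the neck of $C_s$ into the unit ball by continuity, so it is $J$-holomorphic. On $B$, it has the same image as $u$ under $\Pi$ by construction, and under $\Pi'$ by assumption. The two maps agree on $B$ by Lemma \ref{overlap}.
\end{proof}

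\begin{lemma}\label{linear}
The derivative $d\cG:V\to\cH'$ at $(\zeta_0,0)$ is onto, and restriction to $\Sigma$ identifies $\ker D$ with its kernel.
\end{lemma}
\begin{proof}
For $(\xi,\dot e)\in V$, let $\xi^\sharp$ be the solution of the linearized equation on the nodal necks with $\Pi\xi^\sharp=\Pi\xi$. It is unique by Lemma \ref{fibre}, and $d\cG(\xi,\dot e)=\Pi'(\xi-\xi^\sharp)$. By Lemma \ref{overlap}, this vanishes exactly when $\xi=\xi^\sharp$ on $B$. In that case the two sections patch to an element of $\ker D$. By uniqueness of $\xi^\sharp$, each element of $\ker D$ is recovered in this way from its restriction to $\Sigma$.

Given $g\in\cH'$, choose $\beta\in H^3(B)$ with $D\beta=0$, $\Pi\beta=0$ and $\Pi'\beta=g$. Let $\chi$ be a cutoff function on $B$ which is $1$ near the inner circles and $0$ near the outer ones. The form $D(\chi\beta)$ is smooth and compactly supported in the interior of $B$, so it extends by zero to $\tilde C$. By regularity, we can solve $D(\gamma,\dot e)=-D(\chi\beta)$ on $C$. Put
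\[
\xi=\gamma+\chi\beta\ \text{ on }\Sigma,\qquad\xi'=\gamma-(1-\chi)\beta\ \text{ on the necks},
\]
extending the cut off terms by zero. Then $(\xi,\dot e)\in V$, $D\xi'=0$, and $\xi-\xi'=\beta$ on $B$. Since $\Pi\beta=0$, we have $\xi'=\xi^\sharp$. Hence $d\cG(\xi,\dot e)=g$.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{rep}}

\emph{Proof of (2).} By Lemma \ref{linear} and the admissibility of $\kappa$, the map
\begin{align}
\Phi(\zeta,\sigma)=\big(s,\ \sigma,\ \kappa(\zeta),\ \cG(\zeta,\sigma)\big)\in\cS\times\bC^d\times\bR^r\times\cH'
\end{align}
is a local diffeomorphism at $(\zeta_0,0)$. Define the smooth map $\zeta(s,\sigma,y)$ by
\begin{align}\label{zeta}
\Phi(\zeta(s,\sigma,y),\sigma)=(s,\sigma,y,0).
\end{align}
For $(s,y)$ in a neighborhood $\cU$ of $(s_0,0)$ in $\cS_{\log}\times\bR^r$, Lemma \ref{matching} extends $\zeta(s,\sigma(s),y)$ to a solution $\psi(s,y)$. On the interior of $\Sigma$, its map is a smooth function of the point and of $(s,\sigma(s),y)$, by (E2). On the $j^{\text{th}}$ neck, it is
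\begin{align}
U_j\big(z_j,\ w_j,\ t_j\log|z_j|,\ t_j\log|w_j|,\ \zeta(s,\sigma(s),y)\big).
\end{align}
So this family belongs to $\fM(\cU)$, and $\psi:\cU\to M$ is a morphism by Lemma \ref{classify}. By construction, $(\rho,\kappa)\circ\psi$ is the identity. By Lemma \ref{matching} and the local injectivity of $\Phi$, the map $\psi\circ(\rho,\kappa)$ is the identity near $m_0$. Hence $(\rho,\kappa)$ is a local isomorphism, and the universal map is a morphism over a neighborhood of $m_0$.

Let $m$ be near $m_0$, and suppose that $(\xi,\dot e)\in\ker D_m$ is killed by $d_m\kappa$. Its restriction to $\Sigma$ is a vertical tangent vector to $\cZ$. By Lemma \ref{fibre}, $\xi$ agrees on the $j^{\text{th}}$ neck with the derivative of $U_j(\iota,\zeta)$ along this vector. The vector is therefore killed by $d\Phi$, so it vanishes, and then so does $(\xi,\dot e)$. Thus $d_m\kappa:\ker D_m\to\bR^r$ is injective. Since $D_m$ has index $r$, it follows that $m$ is regular and $\kappa$ is admissible at $m$.

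\emph{Proof of (3) and (1).} Let $m=(s,u,e)$ be any solution. Smooth forms supported away from the nodes are dense in $L^4$. So we can choose a space $E'$ of such forms which maps isomorphically to $\coker D_m$. Extend them from the graph of $u$ to perturbation terms $P'$ over a neighborhood of $s$, and let $M'$ be the moduli space for $P\oplus P'$. The point $(m,0)\in M'$ is regular, with kernel $\ker D_m$. Near $m$, the space $M$ is the zero set of the projection $M'\to E'$. This holds as differential spaces, because the generators of the sheaf of $M'$ restrict to those of $M$. Now (3) follows from (2). The universal map of $M$ is locally a restriction of that of $M'$, so it is a morphism. Lemma \ref{classify} gives (1).

\emph{Proof of (4).} Nodal coordinates pull back to nodal coordinates, so $\cS'_{\log}\to\cS_{\log}$ is a morphism. The two spaces in question are homeomorphic by the characterization of the $C^0$ topology. Admissible functions pull back to admissible functions. So near a regular point, the same map identifies both spaces with an open subset of $\cS'_{\log}\times\bR^r$. The general case follows by passing to zero sets as in (3). \qed

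\begin{remark}\label{recover}
The charts $(\rho,\kappa)$ are rel--$C^\infty$ compatible, and the universal map is rel--$C^\infty$ in them. Any rel--$C^\infty$ family of solutions pulls $\kappa$ back to a rel--$C^\infty$ function. Thus Theorem \ref{rep} implies \cite[Theorem 3.5]{Sw}.

Smooth structures are obtained by pullback. Let $T\to\cS$ be a smooth map from a manifold along which each $t\log|t|$ becomes smooth, as happens for the exponential gluing profile of \cite{HWZ}. Then $T\to\cS_{\log}$ is a morphism, and the pullback of the regular locus is canonically a smooth manifold submersing onto $T$.
\end{remark}

\section{The First Logarithmic Term}\label{nij}

Our convention for the Nijenhuis tensor is
\[
N(a,b)=[Ja,Jb]-J[Ja,b]-J[a,Jb]-[a,b].
\]
It is antisymmetric and conjugate linear in each argument, where $\bC$ acts on $T_X$ through $J$.

\subsection{Computation of the Coefficient}

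\begin{lemma}\label{jump}
In Theorem \ref{neck-thm}, fix $p$ and suppress it from the notation. Suppose that $u(0,0)=0$ and $q(0)=0$, and write $u(z,0)=az+O(|z|^2)$ and $u(0,w)=bw+O(|w|^2)$. For $\tau\in\bC$, define by real differentiation
\[
\beta_+(z)=D_{\sigma_-}U(z,0,0,0)\,\tau,\qquad\beta_-(w)=D_{\sigma_+}U(0,w,0,0)\,\tau.
\]
Then $\beta_\pm$ solve the linearized equation on the two discs, $\Pi\beta=0$, and
\begin{align}
\beta_+(0)-\beta_-(0)=-\tfrac12\bar\tau\,N(a,b).
\end{align}
\end{lemma}
\begin{proof}
Take $t=\lambda\tau$ with $\lambda\to0^+$. On compact subsets of $0<|z|\le1$ we have
\[
u(z,t/z)=u(z,0)+\beta_+(z)\,\lambda\log\lambda+O(\lambda)
\]
in every $C^k$ norm, and similarly on the other disc. Substituting this into $\cF(u)=0$ and $\Pi u=h$ gives the first two claims.

Write $dq(0)y=q'(y)+q''(\bar y)$, with $q'$ and $q''$ complex linear. Evaluating $N$ on vector fields on which $\omega$ is constant gives $\omega\circ N=4(d\omega)^{0,2}$. At the origin, this reads
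\begin{align}\label{N-q}
N(a,b)=4\big(q''(\bar a)\bar b-q''(\bar b)\bar a\big).
\end{align}
Put $L_\pm=D_{\sigma_\pm}U(0)$. The part of $\hat u$ of degree one is $az+bw$. The part of degree two is $u_2=L_+(t)\log|z|+L_-(t)\log|w|$ plus a quadratic polynomial in $z,\bar z,w,\bar w$. In degree two, the equation $\cF(u)=0$ says that
\[
\tb u_2+\big(q'(az+bw)+q''(\bar a\bar z+\bar b\bar w)\big)(\bar a\bar z-\bar b\bar w)=0.
\]
Extract the terms in $t$ and $\bar t$. The quadratic polynomial in $u_2$ contributes none, so
\[
\tfrac12(L_+-L_-)(t)+\bar t\,\big(q''(\bar b)\bar a-q''(\bar a)\bar b\big)=0.
\]
By \eqref{N-q}, $(L_--L_+)(\tau)=-\frac12\bar\tau N(a,b)$, which is the last claim.
\end{proof}

Let $m_0=(s_0,u_0,e_0)$ be regular, and choose nodal coordinates at the nodes $\nu_j$ of $C=C_{s_0}$. Let $\nu_j^+,\nu_j^-\in\tilde C$ be the origins of the $z_j$-branch and the $w_j$-branch. Define
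\begin{align}
N_j=N\big(du_0(\partial/\partial\operatorname{Re}z_j),\ du_0(\partial/\partial\operatorname{Re}w_j)\big)\in T_{u_0(\nu_j)}X.
\end{align}
Whether $N_j$ vanishes does not depend on the coordinates.

\begin{proposition}\label{first-order}
Let $\kappa$ be admissible at $m_0$. For $\tau\in\bC^d$, there is a unique element $\gamma_\tau=(\xi_\tau,\dot e_\tau)$ of $\Omega^0(\tilde C,u_0^*T_X)\oplus E$ which solves the linearized equation on $\tilde C$ and satisfies
\begin{align}
d_{m_0}\kappa(\gamma_\tau)=0,\qquad\xi_\tau(\nu_j^+)-\xi_\tau(\nu_j^-)=-\tfrac12\bar\tau_jN_j\quad(1\le j\le d).
\end{align}
Near $m_0$, each evaluation function $f$ can be written as $F(s,\sigma(s),\kappa)$ with $F$ smooth and
\begin{align}
D_\sigma F(s_0,0,\kappa(m_0))\,\tau=d_{m_0}f(\gamma_\tau).
\end{align}
\end{proposition}
\begin{proof}
The difference of two choices of $\gamma_\tau$ lies in $\ker D_{m_0}$ and is killed by $d_{m_0}\kappa$, so it is zero. Multiplying $z_j$ and $w_j$ by $c>0$ replaces $\sigma_j(s)$ by $c^2\sigma_j(s)$ plus a smooth function, and $N_j$ by $c^{-2}N_j$. This does not affect the statement. We may therefore use the setup of \S\ref{constr}, with necks that also avoid the sections occurring in $f$.

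Take $F=f\circ\zeta$, with $\zeta$ as in \eqref{zeta}, and let $(\xi,\dot e)=D_\sigma\zeta(s_0,0,0)\tau$. This vector lies in $V$ and is killed by $d\kappa$. Let $\beta$ be given on the $j^{\text{th}}$ neck by Lemma \ref{jump}, applied to $U_j$ and $\tau_j$. Differentiating $\cG=0$ and using \eqref{neck-map} gives $\Pi'(\xi-\xi^\sharp-\beta)=0$. We also have $\Pi(\xi-\xi^\sharp-\beta)=0$, so $\xi=\xi^\sharp+\beta$ on $B$ by Lemma \ref{overlap}. Hence $\xi^\sharp+\beta$ extends $\xi$ to a solution on $\tilde C$. Since $\xi^\sharp$ is continuous at the nodes, the jumps of the extension are those of $\beta$. Together with $\dot e$, it is the required $\gamma_\tau$.
\end{proof}

In local coordinates on $\cS$, consider a ray $s=s_0+\lambda\dot s$ and put $\tau_j=dt_j(\dot s)$. Then $\sigma(s)=\tau\lambda\log\lambda+O(\lambda)$. So if $m_\lambda\to m_0$ are solutions over this ray with $\kappa(m_\lambda)=\kappa(m_0)+O(\lambda)$, every evaluation function satisfies
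\begin{align}\label{ray}
f(m_\lambda)=f(m_0)+d_{m_0}f(\gamma_\tau)\,\lambda\log\lambda+O(\lambda).
\end{align}

\subsection{Optimality}

\begin{theorem}\label{sharp}
\begin{enumerate}[\normalfont(1)]
\item Suppose that $m_0$ is regular and that $N_j\ne0$ for all $j$. Then each $t_j\log|t_j|$ is an evaluation function near $m_0$. Thus, near $m_0$, the sheaf $\cO_M$ consists exactly of the evaluation functions.
\item Suppose that $m_0$ is regular and that, for some $j$, both $N_j$ and $dt_j(s_0)$ are nonzero. Then $\rho$ has no continuous local section through $m_0$ along which all evaluation functions are locally Lipschitz.
\item Suppose that, for every fibre of $\pi$, the differentials $dt_j$ at its nodes are linearly independent, as is the case if $\pi$ is versal. For an open subset $\cU$ of the regular locus, the following are equivalent.
\begin{enumerate}[\normalfont(a)]
\item There is a $C^1$ structure on $\cU$ for which $\rho:\cU\to\cS$ is a $C^1$ submersion and all evaluation functions are $C^1$.
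\item At every point of $\cU$, all the $N_j$ vanish.
\end{enumerate}
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The jumps of $\xi_\tau$ determine $\tau$, so the real linear map $\tau\mapsto\xi_\tau$ is injective. Choose finitely many smooth points $x_i\in C$ such that $\tau\mapsto(\xi_\tau(x_i))_i$ is injective. Extend them to sections, and let $f$ consist of local coordinates of the points $u(x_i(s))$. With $F$ as in Proposition \ref{first-order}, the map $(s,\sigma,y)\mapsto(s,F(s,\sigma,y),y)$ is an immersion at the base point. A smooth local left inverse expresses $\sigma(s)$ as a smooth function of $s$, $f$ and $\kappa$.

(2) Suppose that such a section exists, and restrict it to a ray with $\tau_j\ne0$. Since $\kappa$ is Lipschitz along the section, \eqref{ray} applies. It shows that $d_{m_0}f(\gamma_\tau)=0$ for all $f$. Then $\xi_\tau$ vanishes at all smooth points, which contradicts its nonzero jump at $\nu_j$.

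(3) A $C^1$ submersion has $C^1$ local sections through every point, so (a) implies (b) by (2). Assume (b). It suffices to show that each evaluation function $f=F(s,\sigma(s),y)$ is $C^1$ in each chart $(s,y)=(\rho,\kappa)$, since the transition maps are made of such functions. Include $t_1,\ldots,t_d$ among the coordinates on $\cS$.

At a point of the chart with $t_j=0$, move to $t_j=\lambda\tau_j$ and keep all other coordinates fixed. Then $f$ changes by $(D_{\sigma_j}F)\tau_j\,\lambda\log\lambda+O(\lambda)$. By (b), all $\gamma_\tau$ vanish at this point, so the change is $O(\lambda)$ by \eqref{ray}. Hence $D_{\sigma_j}F(s,\sigma(s),y)$ vanishes where $t_j=0$, and it is $O(|t_j\log|t_j||)$ nearby. As $d(t_j\log|t_j|)=O(|\log|t_j||)$, the differential of $f$ extends continuously across $t_1\cdots t_d=0$. Since $f$ is continuous, it is $C^1$.
\end{proof}

\begin{remark}\label{coord-change}
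In the situation of (2), assume $r\geq1$. Choose a ray with $\tau_j\neq0$ and a real evaluation function $f$ with $d_{m_0}f(\gamma_\tau)\ne0$. Adding a small nonzero multiple of $f$ to one component of $\kappa$ gives another admissible function. By \eqref{ray}, the transition map between the two charts is not Lipschitz.
\end{remark}

\begin{corollary}\label{conics}
Let $J$ be an almost complex structure on $\bC\bP^2$ tamed by the Fubini--Study form. Let $\pi$ be the family $\{x_1x_2=tx_0^2\}\subset\bC\bP^2\times\bC$ over $\bC$, let $E=0$, and let $\cU$ be the space of regular maps of degree two. Then $\cU$ has a $C^1$ structure as in Theorem \ref{sharp}(3)(a) if and only if $J$ is integrable.
\end{corollary}
\begin{proof}
If $J$ is integrable, then $N=0$ and condition (b) holds. Otherwise, by the Newlander--Nirenberg theorem, $N\ne0$ at some point $x$. In complex dimension two, $N$ is then nonzero on every complex basis of the tangent space at $x$. By Gromov's theorem \cite[2.4.A]{Gromov}, any two points lie on an embedded $J$-holomorphic sphere of degree one. Choose two distinct such spheres through $x$. They are transverse by positivity of intersections. Joining them at $x$ gives a map on $C_0$ with $N_1\ne0$.

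It remains to check that this map is regular. On each sphere, the linearized operator preserves the tangent line bundle, of degree $2$, and induces a real linear Cauchy--Riemann operator on the normal bundle, of degree $1$. On a line bundle of degree $k\ge0$ over the sphere, such an operator is onto, its kernel has real dimension $2k+2$, and a nonzero element of its kernel has at most $k$ zeros \cite[Appendix C]{MS}. Evaluation at $k+1$ distinct points is thus an isomorphism on the kernel, so evaluation at one point is onto. It follows that the full operator on each sphere is onto, and that its kernel surjects onto $T_x\bC\bP^2$. Hence the operator on the nodal curve is onto, and condition (b) fails.
\end{proof}

\section{Stable Maps}\label{stable}

Take $E=0$. Let $\bC_{\log}$ be $\bC$ with the sheaf generated by $t$ and $t\log|t|$. We recall the \'etale charts for the moduli stack $\Mbar_{g,k}(X,J)$ of stable maps from \cite[\S6.3]{Sw}.

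Given a stable map $u$, add a minimal set of marked points $y_1,\ldots,y_b$ which stabilize its domain and at which $u$ is immersed. Choose smooth functions $g_i:X\to\bC$ such that $g_i\circ u$ has a nondegenerate zero at $y_i$. Let $M$ be the moduli space for the universal deformation $\cC\to\cV$ of the stabilized domain, and consider the evaluation function $\mathbf g=(g_i(u(y_i(s))))_i$ on $M$. Near $u$, the zero set $M^\flat$ of $\mathbf g$ is an \'etale chart \cite[Proposition 6.8]{Sw}. If $u$ is regular, then $d\mathbf g:\ker D_u\to\bC^b$ is onto \cite[Lemma 6.7]{Sw}.

\begin{theorem}
Near a regular stable map with $d$ nodes, the differential space $M^\flat$ is isomorphic to an open subset of $\bC_{\log}^d\times\bR^l$ for some $l$. The transition maps between these charts are isomorphisms of differential spaces. Thus the regular locus of $\Mbar_{g,k}(X,J)$ is canonically an orbifold modelled on the spaces $\bC_{\log}^d\times\bR^l$.
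\end{theorem}
\begin{proof}
Complete $\mathbf g$ to an admissible function. By Theorem \ref{rep}(2), $M^\flat$ is locally $\cV_{\log}\times\bR^{r-2b}$. The $t_j$ are part of a coordinate system on $\cV$, which gives the first claim.

Suppose that points of two charts $M_1^\flat$ and $M_2^\flat$ represent isomorphic stable maps. Use the isomorphism to transport the added marked points of the second to the domain of the first. There they are nondegenerate zeros of the functions $g_{2,i}\circ u$. These functions are smooth in the point of the domain and in $(s,\sigma(s),y)$. By the implicit function theorem, with $\sigma$ as an independent variable, the zeros extend to local morphisms $M_1^\flat\to\cC_1^\circ$ over $\cV_1$.

Let $\cW$ be the fibre power of $\cC_1^\circ$ over $\cV_1$ with one factor for each of these points. We have obtained a local morphism from $M_1^\flat$ to $\cW_{\log}\times_{(\cV_1)_{\log}}M_1$. By universality, the pulled back family over $\cW$, with its original $k$ marked points and the new ones, is locally induced by a holomorphic map $\cW\to\cV_2$. Two applications of Theorem \ref{rep}(4) give locally
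\[
\cW_{\log}\times_{(\cV_1)_{\log}}M_1\cong\cW_{\log}\times_{(\cV_2)_{\log}}M_2.
\]
The resulting local morphism $M_1^\flat\to M_2$ lands in $M_2^\flat$ and preserves the families of stable maps, so it is the transition map. Its inverse is a morphism by symmetry.
\end{proof}

\appendix
\section{Two Calculus Lemmas}\label{appx}

Here $\cP$ is an open subset of a separable Hilbert space. The first lemma is Borel's theorem with parameters in $\cP$.

\begin{lemma}\label{borel}
Let $K$ be a point or a product of closed discs. Given smooth functions $c_\alpha$ on $K\times\cP$, indexed by $\alpha\in\mathbb N^l$, there is a smooth function on $\bR^l\times K\times\cP$ whose Taylor series along $y=0$ is $\sum c_\alpha y^\alpha$.
\end{lemma}
\begin{proof}
Fix $\alpha$. Cover $\cP$ by countably many open balls $B_i$, $i\ge1$, such that $3B_i\subset\cP$ and the derivatives of $c_\alpha$ of order at most $|\alpha|$ are bounded on $K\times2B_i$. Take radial bump functions $\varphi_i$ which equal $1$ on $B_i$ and are supported in $2B_i$. The functions $\psi_{\alpha,i}=\varphi_i\prod_{j<i}(1-\varphi_j)$ form a locally finite partition of unity, and each has bounded derivatives.

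Let $\chi$ be a bump function on $\bR^l$ equal to $1$ near $0$. For sufficiently large $\lambda_{\alpha,i}$, all derivatives of order less than $|\alpha|$ of
\[
G_{\alpha,i}=\chi(\lambda_{\alpha,i}y)\,y^\alpha\,\psi_{\alpha,i}\,c_\alpha
\]
are bounded by $2^{-|\alpha|-i}$. For each $k$, the part of $\sum G_{\alpha,i}$ with $|\alpha|\le k$ is locally finite, and the remaining part converges uniformly with $k$ derivatives. So the sum is smooth and has the required Taylor series.
\end{proof}

The second lemma uses the notation and conventions of \S\ref{neck}.

\begin{lemma}\label{flat}
Let $f$ be a moderate function on $(\cN\setminus A_0)\times\cP$ with $f=O(|t|^k)$ for every $k$. Then the extension of $f$ by zero is smooth on $\cN\times\cP$.
\end{lemma}
\begin{proof}
Let $x\in\cN$ have $t\ne0$ small, and put $\delta=|t|^b$ with $b\ge2$. The ball of radius $\delta$ about $((1-\delta)x,p)$ lies in $\cN\times\cP$, within distance $3\delta$ of $(x,p)$. Within that distance, $|t|$ changes by a factor of at most $2$. Apply Taylor's formula on the ball, and then the mean value inequality between its centre and $(x,p)$. This gives
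\[
\|Df(x,p)\|\le C\big(\delta^{-1}\sup\|f\|+\delta\sup\|D^2f\|\big),
\]
where the suprema are taken within distance $3\delta$ of $(x,p)$. Since $D^2f=O(|t|^{-c})$ for some $c$ and $b$ is arbitrary, $Df=O(|t|^k)$ for every $k$. The argument applies to functions with values in a Banach space, so by induction the same holds for all derivatives of $f$. As $|t|$ is at most the distance from $x$ to $A_0$, the extension of each derivative by zero is differentiable along $A_0\times\cP$, with derivative zero.
\end{proof}

\end{document}
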